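\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BE}{\mathbb E}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BV}{\mathbb V}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bd}{\mathbf d}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\title{Heights of Special Cycles and Griffiths Groups in Towers of Unitary Shimura Varieties}
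\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in suitable congruence towers of compact unitary Shimura varieties of dimension $2r-1\ge3$, special cycles span a subspace of the Griffiths group of dimension at least a constant times the volume. On this subspace the Beilinson--Bloch height pairing is definite, with the sign conjectured by Beilinson. The result is unconditional for towers with $r$ and the degree of the totally real field odd and no bad inert place. For the other towers it depends on the same hypothesis as the arithmetic inner product formula of Li and Liu. The main step is a theorem on the sign and size of central $L$-derivatives for unitary groups of any rank. It gives the Keating--Snaith upper bound, and the matching lower bound up to a constant which is uniform in local conditions, such as conditions of Iwahori level.
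\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Kudla and Rapoport \cite{KR}, now a theorem of Li and Zhang \cite{LZ}, expresses intersection numbers of special cycles as derivatives of representation densities. Analogues at other levels were proved in \cite{LL2} and \cite{Luo}, and Cho, He, Lee and Zhang \cite{CHLZ} have proposed one at Iwahori level. A main purpose of these identities is the arithmetic inner product formula \cite{LL1,LL2}, which equates the height of an arithmetic theta lift with a central derivative $L'(\frac12,\pi)$. The modularity hypothesis in that formula was removed by Raum \cite{Raum}.

The formula gives a nonzero cycle only if the derivative is nonzero. It gives the sign predicted by Beilinson's index conjecture \cite{Bei} only if the derivative is positive. In this paper, we show that the derivative is positive, and determine its size, for a positive proportion of the $\pi$ in a tower. We then deduce that special cycles generate as much as this allows.

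We begin with the geometric statement. Let $E/F$ be a CM extension with $F\ne\BQ$, and let $n=2r\ge4$. As in \cite{LL2}, assume that the $2$-adic places of $F$ split in $E$, and that the places ramified in $E$ are unramified over $\BQ$. Let $\mathtt V^\heartsuit$ be the set of \cite[Definition 1.1]{LL2}; it contains all but finitely many finite places. Fix a split place $\fp\in\mathtt V^\heartsuit$ of norm $q$. Fix a finite set $S_0\subset\mathtt V^\heartsuit$ of inert places, unramified over $\BQ$, such that $r[F:\BQ]+|S_0|$ is odd.

Let $\BV$ be the incoherent totally positive hermitian space of rank $n$ whose finite places of Hasse invariant $-1$ are those in $S_0$. Given a neat level $K^\fp$ away from $\fp$, let $X_m$ be the Shimura variety of $\U(\BV)$ with principal level $\fp^m$ at $\fp$. It is projective of dimension $2r-1$ over $E$, and its volume has order $q^{mn^2}$.

\begin{theorem}\label{main}
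If $S_0\neq\emptyset$, assume \cite[Hypothesis 6.6]{LL1}. There are $K^\fp$ and $c>0$ such that, for all large $m$, the space $\CH^r(X_m)^0_\BC$ of homologically trivial classes has a subspace $\mathcal C_m$, spanned by arithmetic theta lifts, with the following properties.
\begin{enumerate}
\item $\dim\mathcal C_m\ge c\,q^{mn^2}$.
\item $\mathcal C_m$ injects into the Griffiths group of $X_{m,\overline E}$, tensored with $\BC$.
\item $(-1)^r$ times the Beilinson--Bloch height pairing is positive definite on $\mathcal C_m$.
\end{enumerate}
\end{theorem}

The hypothesis describes the Galois representation in the middle cohomology. If $r[F:\BQ]$ is odd we may take $S_0=\emptyset$, and then it is not needed.

For the analytic statement, let $E/F$ be any CM extension, with quadratic character $\eta$, and let $n\ge2$ be any integer. Let $D$ be a central division algebra of degree $n$ over $E$ with a positive involution $*$ of the second kind, and put $G=\{g\in D\mid g^*g=1\}$. Fix a unitary Hecke character $\chi$ of $E$ restricting to $\eta^n$. Fix a finite place $\fp$ of $F$ at which $D$ splits, with norm $q$ and uniformizer $\varpi$, and an order $\mathcal O\subset D_\fp$. Put $K(m)=G(F_\fp)\cap(1+\varpi^m\mathcal O)$. Let $\Sigma=S\sqcup\{\fp\}\sqcup\{v\mid\infty\}$ be a finite set of places outside which all data are unramified and $q_v\geq5$.

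Let $f\in C_c^\infty(G(F_S))$ have $L^2$-norm $1$. Consider the automorphic representations $\pi$ of $G$ which are trivial at infinity and unramified outside $\Sigma$. If $\pi$ has multiplicity $m(\pi)$, give it the weight
\[
\mu_m(\pi)=\vol K(m)\cdot m(\pi)\,\|\pi_S(f)\|_{\mathrm{HS}}^2\,\dim\pi_\fp^{K(m)}.
\]
This is a probability measure for large $m$. Write $L^\Sigma(s,\pi)$ for the partial standard $L$-function twisted by $\chi$, and put
\[
\mathfrak z(\pi)=\frac{\log|(L^\Sigma)'(\frac12,\pi)|-\frac12\log m}{\sqrt{\log m}},\qquad
\varepsilon_f=\limsup_{m\to\infty}\mu_m\{L^\Sigma(\tfrac12,\pi)\ne0\}.
\]
We are interested in those $f$ which select root number $-1$, exactly or approximately, so that $\varepsilon_f$ is zero or small. Let $\CG$ be the standard Gaussian measure.

\begin{theorem}\label{analytic}
There is $c>0$, independent of $f$, such that for every open interval $I$ and every real $t$,
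\begin{gather*}
\liminf_{m\to\infty}\mu_m\{L^\Sigma(\tfrac12,\pi)=0,\ (L^\Sigma)'(\tfrac12,\pi)>0,\ \mathfrak z(\pi)\in I\}\ \ge\ c\,\CG(I)-\varepsilon_f,\\
\limsup_{m\to\infty}\mu_m\{L^\Sigma(\tfrac12,\pi)=0,\ \mathfrak z(\pi)\ge t\}\ \le\ \CG([t,\infty)).
\end{gather*}
\end{theorem}

The mean and variance are those predicted by the random matrix model of Keating and Snaith \cite{KS}. The uniformity in $f$ is what lets us treat the places in $S_0$. The representations required there have Iwahori level, and a test function isolates them only approximately.

The model for Theorem \ref{main} is the lower bound for the rank of $J_0(N)$ due to Kowalski--Michel \cite{KM} and VanderKam \cite{Van}. For curves, the sign is given by the N\'eron--Tate height and the Griffiths group vanishes. For quadratic twists of an elliptic curve, Radziwi\l\l\ and Soundararajan proved the Gaussian upper bound for central values \cite{RS1} and, under GRH, a lower bound up to a constant \cite{RS2}. Weighted limit theorems were proved in \cite{BELP}. For recent moment estimates beyond $\GL_2$, see \cite{BD} and \cite{WW}.

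Let us explain the proof. By the doubling method \cite{PSR}, the $L$-values are the eigenvalues of a kernel obtained by restricting an Eisenstein series. Their second moment is therefore a mean square of that series. For $n=1$ this is the familiar evaluation at Heegner points; compare \cite{MV}. Raising the level amounts to translating one fixed Eisenstein series, which we cut into three wave packets. Two of them lie high in the cusp and unfold to Plancherel norms. The third is estimated by mixing. This gives the second moment, twisted by any short Hecke polynomial, without loss of logarithms. A nonnegative mollifier then detects the sign. It combines the truncated exponential of \cite{RS1} with smooth sieve weights, handled as in \cite[Appendix D]{GT}.

We do not prove the conjecture of \cite{CHLZ}, and we do not use it. The constants $c$ are small. In particular, we do not prove Beilinson's index conjecture for all special cycles.

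\subsection*{Notation}
\begin{enumerate}
\item $\BA$ is the ring of adeles of $F$, and $[G]=G(F)\backslash G(\BA)$. Automorphic quotients, $G(F_\infty)$, and the hyperspecial subgroups $K_v\subset G(F_v)$ for $v\notin\Sigma$ have volume $1$.
\item We write $m=m_0+2k$, with $m_0$ large and fixed. Two choices of $m_0$ cover all large $m$. We put $N=q^{2k}$ and $\lambda=\log N$, and write $\langle\cdot\rangle$ for the average against $\mu_m$.
\item Constants in $O(\cdot)$ and $\ll$ may depend on $f$. We write $A\lesssim B$ if $A\le CB$ for all sufficiently large $m$, with $C$ independent of $f$. Constants $C$ in exponents are independent of $f$ and of the small parameters $\vartheta,\delta$ below.
\end{enumerate}

\section{Doubling kernels}

\subsection{Eisenstein series}
In this subsection, we realize the $L$-values at all levels by a single Eisenstein series.

Let $H$ be the unitary group of the right $D$-module $D^2$ with the form $x_1^*y_1-x_2^*y_2$, and let $\iota:G\times G\to H$ be the diagonal embedding. Let $P$ be the stabilizer of the line $\Delta=(1,1)D$. For $p\in P$, let $\det p$ be the reduced norm of $p|_\Delta$. Every isotropic line is $(g,1)D$ for a unique $g\in G(F)$. Hence
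\begin{equation}\label{orbit}
P(F)\backslash H(F)=\iota(G(F),1).
\end{equation}

Fix a maximal compact subgroup $K^H$ with $H(\BA)=P(\BA)K^H$, equal to $\iota(G(F_\infty)^2)$ at infinity and hyperspecial, containing $\iota(K_v^2)$, outside $\Sigma$. Put
\[
d(pk)=\log|\det p|_E,\qquad \bd(g)=\max_{\gamma\in H(F)}d(\gamma g).
\]
Since $D$ is a division algebra, $H$ has $F$-rank one. By reduction theory, $\bd$ is proper and bounded below on $[H]$. There is $d_0\geq0$ such that $d(\gamma g)\ge d_0$ for at most one $\gamma\in P(F)\backslash H(F)$, and
\begin{equation}\label{cuspvol}
\int_{\bd\le t}e^{n\bd(g)}\,dg\ll t\qquad(t\ge1).
\end{equation}

Let $I(s)$ be the space of sections with $\Phi(pg)=\chi(\det p)|\det p|_E^{s+n/2}\Phi(g)$, normed by integration over $K^H$. We call $g\mapsto\Phi(\iota(g,1))$ the \emph{restriction} of $\Phi$. The orbit $P(F_v)\iota(G(F_v),1)$ is open with complement of measure zero. So for $\Re s=0$, the norm of a local section is a fixed multiple of the $L^2$-norm of its restriction.

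\begin{definition}
Let $\Phi^{(m)}_s\in I(s)$ be the following section. Outside $\Sigma$ it is the normalized spherical section $\Phi^\Sigma_s$. At $\Sigma$ it is supported on the open orbit, with restriction $1$ at infinity, $f$ at $S$, and $1_{K(m)}$ at $\fp$. Let $\xi^{(m)}_s$ be its restriction and $\CE^{(m)}(g,s)=\sum_\gamma\Phi_s^{(m)}(\gamma g)$ its Eisenstein series. We omit the superscript when $m=m_0$.
\end{definition}

Note that $\|\Phi_{\Sigma,it}\|$ does not depend on $f$ or on the real number $t$.

\begin{proposition}\label{langlands}
There is $0<r_0<1/16$, independent of $f$, such that the following hold.
\begin{enumerate}
\item For $|s|\le4r_0$, the series $\CE(g,s)$ is holomorphic, with constant term $\Phi_s+\Psi_s$. Here $\Psi_s=\Psi_{\Sigma,s}\otimes\Phi^\Sigma_{-s}\in I(-s)$ is holomorphic and $\|\Psi_{\Sigma,0}\|=\|\Phi_{\Sigma,0}\|$.
\item The function $\CE(g,s)-\sum_{\gamma:\,d(\gamma g)\ge d_0}(\Phi_s+\Psi_s)(\gamma g)$ is bounded on $[H]\times\{|s|\le4r_0\}$.
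\item Let $\Phi(t)\in I(it)$ be a continuous family on a compact interval, with finitely many $K^H$-types. The integral of the associated Eisenstein series has squared norm at most $C\int\|\Phi(t)\|^2dt$ in $L^2([H])$, where $C$ depends only on $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Levi subgroup $D^\times$ is anisotropic modulo its centre. So this is Langlands' theory of cuspidal Eisenstein series in rank one \cite[Chapters I, IV, VI]{MW}. The poles are those of the intertwining operator, which is holomorphic and unitary on $\Re s=0$. That operator is a ratio of partial Hecke $L$-functions times local operators at $\Sigma$. Its poles therefore lie in a discrete set independent of $f$.
\end{proof}

Let $a\in H(F_\fp)$ act by $\varpi^{-1}$ on $\Delta$ and by $\varpi$ on $\nabla=(1,-1)D$. It has reduced norm $1$, and $d(a^k)=n\lambda$.

\begin{lemma}\label{translate}
We have $\CE^{(m)}(g,s)=\chi(\det a^k)^{-1}N^{-n(s+n/2)}\CE(ga^k,s)$.
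\end{lemma}

\begin{proof}
With respect to $\Delta\oplus\nabla$,
\[
\iota(g,1)=\frac12\begin{pmatrix}g+1&g-1\\g-1&g+1\end{pmatrix}=p\,n^-(X),\qquad n^-(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix},\quad X=\frac{g-1}{g+1},
\]
where $p\in P(F_\fp)$ is near $1$ when $g$ is. Thus, for $m\ge m_0$, the section $\Phi^{(m)}_{\fp,s}$ is supported on the big cell, and its value at $n^-(X)$ is $1$ if $2X\in\varpi^m\mathcal O$ and $0$ otherwise. Now use $a^{-1}n^-(X)a=n^-(\varpi^{-2}X)$.
\end{proof}

By \eqref{orbit}, and since $\iota(y,y)\in P$, we have for large $\Re s$
\begin{equation}\label{kernel}
\chi(\Nrd y)^{-1}\CE^{(m)}(\iota(x,y),s)=\sum_{\gamma\in G(F)}\xi_s^{(m)}(y^{-1}\gamma x).
\end{equation}
This is the kernel of $\xi^{(m)}_s$ acting on $L^2([G])$. For $v\notin\Sigma$, the Satake transform of $\xi_{v,s}$ is
\begin{equation}\label{satake}
Z_v(s)=L(s+\tfrac12,\pi_v\times\chi_v)\Big/\prod_{i=1}^nL(2s+i,\eta_v^i)
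\end{equation}
by \cite{PSR} and \cite[Theorem 3.1]{Li}. Put $Z(s)=\prod_{v\notin\Sigma}Z_v(s)$, a function of $\pi$. It is real for real $s$, since $\xi_{v,s}$ is then self-adjoint. By \eqref{kernel}, it is holomorphic for $|s|\le4r_0$ whenever $\mu_m(\pi)>0$.

\subsection{Hecke polynomials}
In this subsection, we introduce the operators used for twisting, together with their Plancherel averages.

For split $v\notin\Sigma$, we have $G(F_v)=\GL_n(F_v)$ and $\chi_v=(\chi_1,\chi_1^{-1})$. On the double coset with elementary divisors $(e_i)$, the function $\xi_{v,s}$ equals $\chi_1(\det g)\,q_v^{-(s+n/2)\sum|e_i|}$.

\begin{definition}
\begin{enumerate}
\item For split $v\notin\Sigma$, let $T_v$ be the part of $\xi_{v,0}$ supported on $\sum|e_i|=1$. For inert $v$, put $T_v=0$. Put $t_v=\|T_v\|_2^2$, and $T_\fm=\prod T_v^{j_v}$ for $\fm=\prod v^{j_v}$.
\item A Hecke polynomial $M=\sum c_\fm T_\fm$ has \emph{length at most $X$} if $\sum|c_\fm|\le X$ and only ideals of norm $\mathrm N\fm\le X$ occur.
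\item We identify spherical functions with their Satake transforms. Let $\BE$ be the expectation for the product of the spherical Plancherel measures outside $\Sigma$, so that $\BE[h]=h(1)$. For $\Re s\ge0$, let $\BE_s$ be the expectation for the product measure with local densities $|Z_v(s)|^2/\BE|Z_v(s)|^2$.
\end{enumerate}
\end{definition}

A compactly supported function $h$ on $G$ acts on functions on $H(\BA)$ by $(h\phi)(x)=\int h(g^{-1})\phi(x\iota(g,1))\,dg$. On restrictions this is right convolution by $h$. We have $\|T_\fm\|_1\le\mathrm N\fm^{n/2}$, and translation by the support of $T_\fm$ changes $d$ by $O(\log\mathrm N\fm)$. If $\phi$ is spherical outside $\Sigma$, then $T_\fm\phi$ has principal level $\fm$ there.

Each $T_v$ is self-adjoint, and $t_v=2q_v^{-1}+O(q_v^{-2})$ for split $v$. So Mertens' theorem gives
\begin{equation}\label{mertens}
\sum_{q_v\le X}t_v=\log\log X+\mathrm{const}+O(1/\log X).
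\end{equation}

\begin{lemma}\label{local}
Let $h=1+c_1T_v+c_2T_v^2+O(q_v^{-3/2})$ on the tempered spectrum, with $c_1,c_2$ bounded. Then
\begin{align*}
\BE[Z_v(s)h]&=1+t_v(c_1q_v^{-s}+c_2)+O(q_v^{-4/3})&&(\Re s\ge-\tfrac1{100}),\\
\BE_s|h|^2&=1+t_v\bigl(|c_1|^2+2\Re c_2+4\Re c_1\Re q_v^{-s}\bigr)+O(q_v^{-4/3})&&(\Re s\ge0).
\end{align*}
Moreover, $\|\xi_s^\Sigma*M\|_2^2\lesssim\lambda\,\BE_s|M|^2$ for $\Re s\ge1/\lambda$.
\end{lemma}

\begin{proof}
On the tempered spectrum, $T_v=O(q_v^{-1/2})$ and $Z_v(s)=1+q_v^{-s}T_v+O(q_v^{-1-2\Re s})$, by \eqref{satake}. Also $\BE Z_v(s)=1$, $\BE T_v=0$ and $\BE T_v^2=t_v$. This gives the first formula. For $\Re s\geq0$ it gives, with errors $O(q_v^{-3/2})$,
\[
\BE|Z_v(s)|^2=1+t_vq_v^{-2\Re s},\qquad\BE_sT_v=2t_v\Re q_v^{-s},\qquad\BE_sT_v^2=t_v.
\]
The second formula follows. The last assertion follows from the Plancherel formula and \eqref{mertens}.
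\end{proof}

\begin{lemma}\label{trace}
If $\delta$ is small, $m$ is large and $M$ has length at most $N^\delta$, then $\langle M\rangle=\BE[M]$.
\end{lemma}

\begin{proof}
The left side is the trace of $(f*f^*)\otimes1_{K(m)}\otimes M$ on $L^2([G])$. If a conjugate of $\gamma\in G(F)$ lies in the support, then $\prod_v|\Nrd(\gamma-1)|_v\ll N^{C\delta-2n}$. By the product formula $\gamma=1$, and this term contributes $\|f\|_2^2M(1)$.
\end{proof}

\section{Twisted moments}

In this section, we fix a small $\vartheta>0$ and then a much smaller $\delta>0$, both independent of $f$. We let $M$ be a Hecke polynomial of length at most $N^\delta$.

\subsection{The first moment}

\begin{proposition}\label{first}
There is a function $\beta$, holomorphic near $0$ and independent of $k$ and $M$, such that $|\beta(0)|\le1$ and
\[
\langle Z(s)M\rangle=\BE[Z(s)M]+N^{-2ns}\beta(s)\,\BE[Z(-s)M]+O(N^{-\delta})\qquad(|s|\le1/\lambda).
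\]
Here $\BE[Z(s)M]$ means the finite sum $(\xi_s^\Sigma*M)(1)$.
\end{proposition}

\begin{proof}
The left side is the trace of $\xi_s^{(m)}*M*f^*$. By \eqref{kernel} and Lemma \ref{translate}, it equals
\[
\chi(\det a^k)^{-1}N^{-n(s+n/2)}\int_{[G]}\chi(\Nrd x)^{-1}(f^*M\CE)(\iota(x,x)a^k,s)\,dx .
\]
Here $\CE$ is evaluated only at points with $d=n\lambda+O(1+\delta\lambda)$. By Proposition \ref{langlands}(2), replacing $\CE$ by $\Phi_s+\Psi_s$ costs $O(N^{C\delta-n^2/2})$. Both $\iota(x,x)$ and $a^k$ lie in $P(\BA)$, so the two terms give the formula with $\beta(s)=(f^*\Psi_{\Sigma,s})(1)$. Finally, $\Psi_{\Sigma,0}$ is invariant under $\iota(G(F_\infty)K(m_0),1)$. Hence $\beta(0)=(\Psi_{\Sigma,0},\Phi_{\Sigma,0})/\|\Phi_{\Sigma,0}\|^2$, which has absolute value at most $1$.
\end{proof}

\subsection{The second moment}
In this subsection, we prove the key estimate. Put
\[
\|M\|_*^2=\sup\{(2+\lambda|s|)^{-20}\,\BE_s|M|^2\ :\ 0\le\Re s\le3/\lambda,\ |s|\le\tfrac14\}.
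\]

\begin{proposition}\label{second}
For $|s_0|\le1/\lambda$, we have $\langle|Z(s_0)M|^2\rangle\lesssim\lambda\|M\|_*^2+O(N^{-\delta})$.
\end{proposition}

The proof is given after three lemmas. We first replace $\iota([G]^2)$ by a thicker measure.

Choose a compact open subgroup $P_0\subset P(F_\fp)$ which fixes all $\Phi_{\fp,s}$ and satisfies $a^{-1}P_0a\subset P_0$. Choose a compact open subgroup $U\subset K^H_\fp$ which fixes all $\Phi_{\fp,s}$ and lies in the open set $\iota(G(F_\fp),1)P_0$. Choose a smooth probability density $\psi$ on $H(F_\infty)$, of small support and invariant under conjugation by $K^H_\infty$. The $K^H_\infty$-type of $\Phi_{\infty,s}$ has multiplicity one. So $\psi$ acts on $\Phi_{\infty,s}$ by a scalar, of absolute value at least $1/2$ for $|s|\le1$.

Let $\nu$ be the distribution on $[H]$ of $\iota(x,y)u$, where $x,y\in[G]$ are uniform and $u\in H(F_\infty)\times U$ has density $\psi\otimes1$. Put
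\[
\|\phi\|_\nu^2=\int|\phi(ga^k)|^2\,d\nu(g).
\]

\begin{lemma}\label{thicken}
We have $\langle|Z(s_0)M|^2\rangle\lesssim\|M\CE(\cdot,s_0)\|_\nu^2$ and $\|e^{n\bd/2}\|_\nu^2\ll\lambda$.
\end{lemma}

\begin{proof}
The squared Hilbert--Schmidt norm of $\xi^{(m)}_{s_0}*M$ is $\vol K(m)\,\langle|Z(s_0)M|^2\rangle$, and $\vol K(m)=N^{-n^2}\vol K(m_0)$. By \eqref{kernel} and Lemma \ref{translate},
\[
\langle|Z(s_0)M|^2\rangle=\frac{N^{-2n\Re s_0}}{\vol K(m_0)}\int_{[G]^2}|M\CE(\iota(x,y)a^k,s_0)|^2\,dx\,dy.
\]
Inserting $u\in U$ before $a^k$ does not change the integral: its $G$-factor is absorbed in $x$, and $a^{-k}P_0a^k$ fixes $\CE$. Inserting $\psi$ costs at most a factor $4$, by Cauchy--Schwarz. This proves the first bound.

After averaging over the finite part of $K^H$ away from $\fp$, the measure $\nu$ has a bounded density with compact support. On the translate of this support by $a^k$ we have $\bd\le C\lambda$. Now use \eqref{cuspvol}.
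\end{proof}

Call a function $\phi$ on $[H]$ \emph{negligible} if $|\phi|\ll N^{-\vartheta r_0^2}e^{n\bd/2}$ on $\{\bd\le C\lambda\}$ for each fixed $C$. Then $|M\phi|\ll N^{C\delta-\vartheta r_0^2}e^{n\bd/2}$ on such sets. So $\|M\phi\|_\nu$ and the $L^2$-norm of $M\phi$ on $\{\bd\le C\lambda\}$ are both $O(N^{-\delta})$.

Fix a smooth probability density $\omega$ with compact support in $(1,2)$, and put
\[
\kappa(w)=N^{\vartheta w^2}\int\omega(y)N^{-\vartheta yw}\,dy .
\]
Then $\kappa(0)=1$, and $\kappa(w)\ll_A(1+\lambda|w|)^{-A}$ for $|\Re w|\le3/\lambda$ and every $A$. For $\sigma\ge0$,
\begin{equation}\label{kappa}
|\kappa(\sigma+it)|\le N^{\vartheta(-\sigma+\sigma^2-t^2)},\qquad|\kappa(-\sigma+it)|\le N^{\vartheta(2\sigma+\sigma^2-t^2)}.
\end{equation}
Let $J(\sigma)$ be the segment from $\sigma-ir_0$ to $\sigma+ir_0$. Define the wave packets
\[
\CE_\pm=\frac1{2\pi i}\int_{J(2/\lambda)}\CE(\cdot,s_0\pm w)\,\kappa(w)\frac{dw}w,\qquad
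\CE_0=\frac1{2\pi i}\int_{J(-\Re s_0)}\CE(\cdot,s_0+w)\bigl(\kappa(-w)-\kappa(w)\bigr)\frac{dw}w.
\]
Apply Cauchy's formula to $\CE(\cdot,s_0+w)\kappa(w)/w$ on the rectangle with vertical sides $J(\pm2/\lambda)$. On the left side, write $\kappa(w)=\kappa(-w)-(\kappa(-w)-\kappa(w))$, and move the second part, which has no pole, to $J(-\Re s_0)$. The horizontal segments are negligible by \eqref{kappa}. Hence
\begin{equation}\label{packets}
\CE(\cdot,s_0)=\CE_++\CE_-+\CE_0+\text{negligible}.
\end{equation}

\begin{lemma}\label{outer}
We have $\|M\CE_\pm\|_\nu\lesssim\lambda^{1/2}\|M\|_*+O(N^{-\delta})$.
\end{lemma}

\begin{proof}
We treat $\CE_+$. For $\CE_-$, exchange the roles of $\Phi$ and $\Psi$ and use Proposition \ref{langlands}(1). Put
\[
\varphi=\frac1{2\pi i}\int_{J(2/\lambda)}\Phi_{s_0+w}\,\kappa(w)\frac{dw}{w}.
\]
Split $\CE$ as in Proposition \ref{langlands}(2), and deform the contour through $J(r_0)$, keeping its endpoints. By \eqref{kappa}, any term which grows at most like $N^{\vartheta\Re w/2}$ gains a factor $N^{-\vartheta r_0^2}$. This applies to the bounded remainder and to $\Psi$. It also applies to $\Phi$ when $d\le\vartheta\lambda/2$, so that $|\varphi|\ll N^{-\vartheta r_0^2}e^{nd/2}$ for $d_0\le d\le\vartheta\lambda/2$. Therefore
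\[
\CE_+(g)=\sum_\gamma(\varphi1_{d\ge\vartheta\lambda/4})(\gamma g)+\text{negligible}.
\]

The function $M(\varphi1_{d\ge\vartheta\lambda/4})$ vanishes for $d<\vartheta\lambda/8$ and equals $M\varphi$ for $d>3\vartheta\lambda/8$. In between it is $O(N^{C\delta-\vartheta r_0^2}e^{nd/2})$. At most one $\gamma$ contributes to its sum. Up to $O(N^{-\delta})$, the norm $\|M\CE_+\|_\nu$ is thus at most
\[
\Bigl(\int\sum_\gamma|M\varphi(\gamma ga^k)|^2d\nu(g)\Bigr)^{1/2}\le\sup_u\Bigl(\int_{G(\BA)}|M\varphi(\iota(g,1)ua^k)|^2dg\Bigr)^{1/2},
\]
where we unfolded using \eqref{orbit}.

Apply Minkowski's inequality in $w$. For $s=s_0+w$ we have $1/\lambda\le\Re s\le3/\lambda$, and the norm on $G(\BA)$ factors. By Lemma \ref{local}, the factor outside $\Sigma$ is $\lesssim\lambda^{1/2}(2+\lambda|s|)^{10}\|M\|_*$. At $\Sigma$, the function $|\Phi_{\Sigma,s}|e^{-d\Re s}$ is a unitary section, so translation by $ua^k$ preserves its norm. Also $d(\iota(g,1))$ is bounded above on $G(F_\Sigma)$, so $d(\iota(g,1)ua^k)\Re s$ is bounded above. Hence the factor at $\Sigma$ is $\lesssim\|\Phi_{\Sigma,s}\|=\|\Phi_{\Sigma,0}\|+O(|s|)$. The rapid decay of $\kappa$ finishes the proof, the term $O(|s|)$ being smaller by a factor $O(1/\lambda)$.
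\end{proof}

\begin{lemma}\label{middle}
We have $\|M\CE_0\|_\nu^2\lesssim\lambda\|M\|_*^2+O(N^{-\delta})$.
\end{lemma}

\begin{proof}
The packet $\CE_0$ lies on the unitary axis, and its kernel is $O_A(\lambda(1+\lambda|w|)^{-A})$. Also $\|M\Phi_{it}\|^2=\|\Phi_{\Sigma,it}\|^2\,\BE_{it}|M|^2$. So Proposition \ref{langlands}(3) gives
\begin{equation}\label{global}
\|M\CE_0\|^2_{L^2([H])}\lesssim\lambda\|M\|_*^2.
\end{equation}

Put $\phi=\CE_01_{\bd\le3\vartheta\lambda}$, so that $|\phi|\ll N^{C\vartheta}$. Then $\CE_0-\phi$ is negligible. Indeed, for $d>3\vartheta\lambda$, deform the contour by $r_0$ to the left for $\Phi$ and to the right for $\Psi$, and use \eqref{kappa}. The bounded remainder is negligible there as it stands. Since $M\phi$ is supported in $\{\bd\leq C\lambda\}$, it suffices by \eqref{global} to show
\begin{equation}\label{mix}
\|M\phi\|_\nu^2=\|M\phi\|_{L^2([H])}^2+O(N^{-\delta}).
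\end{equation}

Expand the square into terms $h=T_\fm\phi\cdot\overline{T_{\fm'}\phi}$. Each $h$ is $O(N^{C(\vartheta+\delta)})$. It is invariant under $U$, under a fixed compact open subgroup at $S$, and under the principal level $\fm\fm'$ outside $\Sigma$. Averaging $\nu$ over the last two groups gives a $U$-invariant density $\nu'\ll N^{C\delta}$, and does not change $\int h(ga^k)\,d\nu$.

Let $H^1$ be the kernel of the reduced norm on $H$. By strong approximation, the $H^1(F_\fp)$-invariant vectors in $L^2([H])$ are the functions of $\Nrd g\in[\U(1)]$. The map $\Nrd:G(\BA)\to\U(1)(\BA)$ is onto, so the projection of $\nu'$ to these vectors is the constant $1$. The group $H^1(F_\fp)$ has rank at least two. On the orthogonal complement, its $U$-invariant matrix coefficients therefore decay at a uniform exponential rate \cite{Oh}. Thus, for some $\epsilon_0>0$ depending only on $H(F_\fp)$,
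\[
\int h(ga^k)\nu'(g)\,dg=\int h\,dg+O(N^{C(\vartheta+\delta)-\epsilon_0}).
\]
Summing over $\fm,\fm'$ gives \eqref{mix} when $\vartheta$ and $\delta$ are small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
Combine Lemma \ref{thicken}, \eqref{packets}, Lemma \ref{outer} and Lemma \ref{middle}.
\end{proof}

\section{The distribution of central derivatives}

\subsection{A nonnegative mollifier}
In this subsection, we construct the mollifier and compute its Plancherel averages.

\begin{definition}
Put $\lambda_0=\lambda/(\log\lambda)^2$. Call $v$ \emph{small} if $\log q_v\le\lambda_0$, and \emph{large} otherwise. Fix a real function $\rho\in C_c^\infty(-1,1)$ with $\rho(0)=1$, and a small $0<\delta'\le\delta/5$. Put
\[
Y=\sum_{v\text{ small}}T_v,\qquad y=\frac Y{\sqrt{\log\lambda}},\qquad j_0=2\lceil50\log\lambda\rceil,
\]
\[
M_0=\sum_{j\le j_0}\frac{(-Y)^j}{j!},\qquad
M_1=\sum_\fm\bigl(-\tfrac12\bigr)^{\#\{v\mid\fm\}}\rho\Bigl(\frac{\log\mathrm N\fm}{\delta'\lambda}\Bigr)T_\fm,
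\]
where $\fm$ runs over squarefree products of large split places.
\end{definition}

Since $j_0$ is even, $M_0>0$ on every unitary representation, and $M_1$ is real. For a fixed real polynomial $Q$ and large $m$, the product $M_0M_1^2Q(y)$ has length at most $N^\delta$. Write $\CG(Q)=\int Q\,d\CG$ and $B=2+\lambda|s|$. In the next two lemmas, $|w|\le1$, and $s$ lies in the range defining $\|\cdot\|_*$. These lemmas do not involve $f$.

\begin{lemma}\label{small}
There are $A_0,C_0>0$, independent of $Q$, such that uniformly in $w$ and $s$,
\[
\BE[Z(w/\lambda)M_0Q(y)]=A_0\lambda_0^{-1/2}(\CG(Q)+o(1)),\qquad
\BE_s|M_0Q(y)|^2\le C_0\lambda_0^{-2}B^9(\CG(Q^2)+o(1)).
\]
\end{lemma}

\begin{proof}
We have $|M_0-e^{-Y}|\le e^{-j_0}e^{3|Y|}$. By Lemma \ref{local}, the function $e^{7|Y|}$ has mean $O(\lambda^{40})$ for $\BE$ and for $\BE_s$, and $\prod_{v\text{ small}}Z_v(w/\lambda)$ has $L^2$-norm $O(\lambda^{1/2})$. So we may replace $M_0$ by $e^{-Y}$.

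Let $u$ be a bounded complex number and $\zeta=u/\sqrt{\log\lambda}$. Lemma \ref{local} and its proof give
\begin{align*}
\BE[Z_v(w/\lambda)e^{(\zeta-1)T_v}]&=1+t_v\bigl(-\tfrac12+\tfrac12\zeta^2+O(\log q_v/\lambda)\bigr)+O(q_v^{-4/3}),\\
\BE_s[e^{(\zeta-2)T_v}]&=1+t_v\bigl(-2+\tfrac12\zeta^2+(4-2\zeta)(1-\Re q_v^{-s})\bigr)+O(q_v^{-4/3}).
\end{align*}
The first factor is positive at $w=\zeta=0$, and the second is positive at $\zeta=0$. By \eqref{mertens}, the sum of $t_v(1-\Re q_v^{-s})$ over small $v$ is at most $2\log B+O(1)$. Taking products, we find $\BE_s[e^{-2Y}]\ll\lambda_0^{-2}B^8$ and
\[
\BE[Z(w/\lambda)e^{-Y+uy}]=(A_0+o(1))\lambda_0^{-1/2}e^{u^2/2},\qquad
\frac{\BE_s[e^{-2Y+uy}]}{\BE_s[e^{-2Y}]}=e^{u^2/2}+o(B).
\]
Now extract Taylor coefficients in $u$ by Cauchy's formula.
\end{proof}

\begin{lemma}\label{large}
There is a function $\alpha$, holomorphic on the unit disc and depending only on $\rho$, with $\alpha(0)>0$, and a constant $A_1>0$, such that uniformly in $w$ and $s$,
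\[
\BE[Z(w/\lambda)M_1^2]=A_1(\lambda_0/\lambda)^{3/4}(\alpha(\delta'w)+o(1)),\qquad
\BE_s[M_1^4]\ll(\lambda_0/\lambda)^{5/2}B^8 .
\]
\end{lemma}

\begin{proof}
Write $\rho(x)=\int p(u)e^{-(1+iu)x}du$, with $p$ a Schwartz function, and put $z=(1+iu)/(\delta'\lambda)$. For any $X\ge N$,
\[
M_1^2=\iint p(u)p(u')\,h_zh_{z'}\,du\,du',\qquad h_z=\prod_{v\text{ large},\ q_v\le X}(1-\tfrac12q_v^{-z}T_v).
\]
Apply Lemma \ref{local} with $c_1=-\frac12(q_v^{-z}+q_v^{-z'})$ and $c_2=\frac14q_v^{-z-z'}$.

Put $B'=B+\lambda|z|+\lambda|z'|$. In the second formula of that lemma, the coefficient of $t_v$ is $-\frac52+O(B'\log q_v/\lambda)$. Its absolute value is always at most $\frac{11}2q_v^{-1/\lambda}$. Split the sum at $\log q_v=\lambda/B'$ and use \eqref{mertens}. This gives $\BE_s|h_zh_{z'}|^2\ll(\lambda_0/\lambda)^{5/2}B'^8$. Minkowski's inequality proves the second assertion.

In the same way, $\BE[Z(w/\lambda)h_zh_{z'}]\ll(\lambda_0/\lambda)^{3/4}(2+|u|+|u'|)^C$, which permits dominated convergence. Let $X\to\infty$. If $\lambda\tau$ stays in a compact subset of the right half-plane, then \eqref{mertens} gives
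\[
\sum_{v\text{ large}}t_vq_v^{-\tau}=-\log(\tau\lambda_0)+\mathrm{const}+o(1).
\]
The first formula of Lemma \ref{local} now yields the first assertion, with
\[
\alpha(w)=\iint p(u)p(u')\frac{(w+1+iu)^{1/2}(w+1+iu')^{1/2}}{(2+iu+iu')^{1/4}}\,du\,du'.
\]
Put $\rho_1(x)=\int p(u)(1+iu)^{1/2}e^{-(1+iu)x}du$. This function is real, and
\[
\alpha(0)=\frac1{\Gamma(\frac14)}\int_0^\infty\rho_1(x)^2x^{-3/4}dx,\qquad\frac1{\Gamma(\frac12)}\int_0^\infty\rho_1(x)x^{-1/2}dx=\rho(0)=1 .
\]
Hence $\alpha(0)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}
Define real functions of $\pi$ by
\[
\Lambda=Z(0)+\frac{Z'(0)}{2n\lambda},\qquad
\mathcal X=\frac{\Lambda M_0M_1^2}{A_0A_1\lambda_0^{1/4}\lambda^{-3/4}}.
\]
The combination $\Lambda$ is chosen to annihilate the function $N^{-2ns}$ in Proposition \ref{first}.

Small and large places are independent for $\BE$ and for $\BE_s$. So Proposition \ref{first} and Lemmas \ref{small} and \ref{large} give
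\[
\langle\mathcal XQ(y)\rangle\longrightarrow\alpha_*\,\CG(Q),\qquad\alpha_*=\alpha(0)+\frac{\delta'(1-\beta(0))\alpha'(0)}{2n}.
\]
The number $\alpha_*$ is real. Since $|\beta(0)|\le1$, we can fix $\delta'$ independently of $f$ so that $\alpha_*\ge\alpha(0)/2$. Next apply Proposition \ref{second} on the circle $|s_0|=1/\lambda$, together with Cauchy's formula and the same two lemmas. This gives
\[
\limsup\,\langle\mathcal X^2Q(y)^2\rangle\le C_1\,\CG(Q^2),
\]
with $C_1$ independent of $f$ and $Q$. Finally, $\langle Q(y)\rangle=\BE[Q(y)]\to\CG(Q)$ by Lemma \ref{trace}.

Consider any subsequential limit in distribution of $(\mathcal X,y)$, and denote its expectation by $\mathbf E$. Then $y$ is standard Gaussian, and $\mathbf E[\mathcal X\mid y]=\alpha_*$ by uniform integrability. The measure $(1+\mathbf E[\mathcal X^2\mid y])\,\CG$ has even moments bounded by a constant times the Gaussian ones, so polynomials are dense in its $L^2$-space. Hence $\mathbf E[\mathcal X^2\mid y]\le C_1$. By Cauchy--Schwarz, the conditional probability of $\mathcal X>\alpha(0)/4$ given $y$ is at least $c=\alpha(0)^2/(16C_1)$. For every open interval $I$ we obtain
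\begin{equation}\label{good}
\liminf\mu_m\{\mathcal X>\alpha(0)/4,\ y\in I\}\ge c\,\CG(I).
\end{equation}
On this set $\Lambda>0$, because $M_0M_1^2\ge0$.

It remains to compare $\log|\Lambda|$ with $Y$. By Lemma \ref{trace} and the orthogonality of the squarefree $T_\fm$, we have $\langle M_1^2\rangle\ll(\lambda/\lambda_0)^{1/4}$. By Proposition \ref{second} and Lemma \ref{small}, we have $\langle\Lambda^2M_0^2\rangle\ll\lambda\lambda_0^{-2}$. So, outside a set of measure $o(1)$,
\[
|Y|\le\log\lambda,\qquad M_1^2\le\log\lambda,\qquad|\Lambda|M_0\le\lambda^{-1/2}(\log\lambda)^3 .
\]
The first inequality implies $M_0=e^{-Y}(1+o(1))$. Therefore
\[
\log|\Lambda|\le Y-\tfrac12\log\lambda+O(\log\log\lambda),
\]
and equality holds, with the same error term, where $\mathcal X>\alpha(0)/4$.

If $L^\Sigma(\frac12,\pi)=0$, then $(L^\Sigma)'(\frac12,\pi)=2n\lambda\Lambda\prod_{i=1}^nL^\Sigma(i,\eta^i)$. The product is a positive constant, and $\log\lambda=\log m+O(1)$. Thus $\mathfrak z\le y+o(1)$ for such $\pi$, and $\mathfrak z=y+o(1)$ if moreover $\mathcal X>\alpha(0)/4$. The first relation gives the upper bound. The second, with \eqref{good} for relatively compact subintervals of $I$, gives the lower bound. \qed

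\section{Special cycles}

In this section, we work in the setting of Theorem \ref{main} and take $\chi=1$. We write $G_r=\U(r,r)$, and $K_{r,v}$ for its standard special maximal compact subgroups.

\subsection{The arithmetic inner product formula}
We first recall what is needed from Li and Liu.

Let $v$ be inert. The finite Iwahori--Hecke algebra of $K_{r,v}$ has a character $\kappa^-$ which is the index character on the generators of $\mathfrak S_r$ and is $-1$ on the remaining generator. A representation is \emph{almost unramified} if its Iwahori invariants contain $\kappa^-$ and its Satake parameter contains $\{q_v,q_v^{-1}\}$; see \cite{Liu} and \cite{LL1}.

\begin{theorem}[{\cite[Theorem 1.5, Corollary 1.7, Remark 1.9]{LL2}, \cite{Raum}}]\label{aipf}
Let $\pi'$ be a cuspidal representation of $G_r(\BA)$. Suppose that it is the holomorphic discrete series of parameter $\{\frac{n-1}2,\dots,\frac{1-n}2\}$ at each infinite place. At the finite places, suppose that it is tempered, almost unramified at $S_0$, and $K_{r,v}$-spherical elsewhere, except at some split places in $\mathtt V^\heartsuit$. If $S_0\ne\emptyset$, assume \cite[Hypothesis 6.6]{LL1}.

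Then $\pi'$ has root number $-1$. The height pairing on its arithmetic theta lift $\Theta(\pi')\subset\varinjlim_K\CH^r(X_K)^0_\BC$ is $L'(\frac12,\pi')$ times an explicit constant times the product of the normalized local doubling integrals. On new vectors, the factors at the nonsplit places and the constant have a nonzero product, of sign $(-1)^r$.
\end{theorem}

At a split place, the local integral of a vector with itself is a squared Hilbert--Schmidt norm, up to a positive factor, and it is not identically zero. The space $\Theta(\pi')$ is a quotient of the product $\sigma$ of the local theta lifts of $\pi'$ to $\U(\BV)$ at the finite places. This product is irreducible and unitary, because $\pi'$ is tempered \cite{GI}. Consequently,
\begin{equation}\label{definite}
L'(\tfrac12,\pi')>0\ \Longrightarrow\ \Theta(\pi')\cong\sigma\text{ and }(-1)^r\langle\ ,\ \rangle\text{ is positive definite on }\Theta(\pi').
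\end{equation}
At a split place, $\sigma_v$ is $\pi'_v$ or its contragredient. At a nonsplit place, the new vector gives a nonzero vector of $\sigma_v$ fixed by a compact open subgroup independent of $\pi'$.

\subsection{Choice of the family}
In this subsection, we choose $D$ and $f$ so that Theorem \ref{aipf} applies to almost all of the family.

Choose a set $W\subset\mathtt V^\heartsuit\setminus\{\fp\}$ of one or two split places, with $|W|\equiv r[F:\BQ]\pmod 2$. By \cite[\S3.3]{CHT}, there is a pair $(D,*)$ such that $D$ is a division algebra at the places above $W$, and $G_v\cong G_{r,v}$ for all finite $v\notin W$. Fix $\Sigma\supset W\cup S_0$.

For $w\in W$, fix a supercuspidal representation $\tau_w$ of $\GL_n(F_w)$ whose parameter is irreducible on inertia, for instance a simple supercuspidal. Let $f_w$ be the conjugate of a matrix coefficient of its Jacquet--Langlands transfer, restricted to the maximal compact subgroup of $G(F_w)$. If $\pi_w(f_w)\ne0$, then $\pi_w$ corresponds to an unramified twist of $\tau_w$. For $v\in S\setminus(W\cup S_0)$, let $f_v$ be a multiple of $1_{K_{r,v}}$.

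\begin{lemma}\label{transfer}
Suppose that $\mu_m(\pi)>0$. Then $m(\pi)=1$ and $\pi$ is tempered. There is a cuspidal representation $\pi'$ of $G_r(\BA)$, with archimedean components as in Theorem \ref{aipf}, which equals $\pi_v$ at finite $v\notin W$ and corresponds to $\pi_w$ at $w\in W$.
\end{lemma}

\begin{proof}
By \cite[Proposition 3.3.1]{CHT}, $\pi$ has a cohomological base change $\Pi$ to $\GL_n(\BA_E)$. It is supercuspidal above $W$, hence cuspidal, and it is tempered by \cite{Car}. Since $G(F_w)$ is anisotropic modulo its centre, no proper endoscopic group contributes to the trace formula for $G$, as in \cite{Kot}. By the stable multiplicity formula \cite[Theorem 5.1.2]{Mok}, the $\Pi$-part of that trace formula is the product of the stable characters of the local packets. Linear independence of characters shows that $m(\pi)=1$ and that $\pi_v$ lies in the packet of $\Pi_v$. Since $\Pi$ is cuspidal, every member of its global packet for $G_r$ is discrete automorphic \cite[Theorem 2.5.2]{Mok}. Each member is supercuspidal at $W$, hence cuspidal.
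\end{proof}

\begin{lemma}\label{iwahori}
For every $\varepsilon>0$, we can choose $f_v$ for $v\in S_0$ such that
\[
\limsup\mu_m\{\pi_v\text{ is not almost unramified for some }v\in S_0\}<\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $e_v$ be the idempotent of $\kappa^-$. Take $f_v=z_v*e_v$, normalized, with $z_v$ in the centre of the Iwahori--Hecke algebra. The Satake parameters of unitary representations form a compact set, on which this centre is dense in the continuous functions. Apply Lemma \ref{trace} with $M=1$ and varying $z_v$. It shows that the distribution of the Satake parameter under $\mu_m$ converges weakly to its distribution under Plancherel measure, weighted by $\|\pi_v(f_v)\|^2_{\mathrm{HS}}$.

Induce the Steinberg representation of $\U(1,1)$, together with unitary unramified characters, to $G_r(F_v)$. The result is tempered, and it contains $\kappa^-$ by Frobenius reciprocity. So a small neighbourhood $\mathcal U$ of its Satake parameter has positive measure for the weight $\|\pi_v(e_v)\|^2_{\mathrm{HS}}$.

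A tempered representation with parameter in $\mathcal U$ has exactly one segment $\{uq_v,uq_v^{-1}\}$ of length greater than one. Here $u$ is near $1$, and $u=u^{-1}$ by self-duality, so $u=1$. Such a representation is therefore almost unramified if it contains $\kappa^-$. Choose $z_v$ so that all but an arbitrarily small part of the weighted Plancherel measure lies in $\mathcal U$.
\end{proof}

\subsection{Algebraic equivalence}

\begin{lemma}\label{griffiths}
Let $\pi'$ be as in Lemma \ref{transfer} and Theorem \ref{aipf}, with $L'(\frac12,\pi')>0$. Then $\Theta(\pi')^K$ injects into the complexified Griffiths group of $X_{K,\overline E}$, for every neat $K$.
\end{lemma}

\begin{proof}
Let $A\subset H^{2r-1}(X_{K,\overline E})$ be spanned by the images of the first cohomology of curves under algebraic correspondences. It is stable under the Hecke algebra and, in the $\ell$-adic realization, under the Galois group. We claim that its $\sigma^K$-isotypic part vanishes.

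The Hodge types of $A$ are $(r,r-1)$ and $(r-1,r)$. By Matsushima's formula and multiplicity one for generic parameters \cite{KMSW}, the multiplicity space of $\sigma^K$ in $A$ has dimension at most $2$.

On the other hand, take $w\in W$ and $\ell$ prime to $w$. The integral models with Drinfeld level at $w$ used in \cite{LL2} exist over an unramified extension of $F_w$, because $w\in\mathtt V^\heartsuit$. Their non-supersingular strata contribute only parabolically induced representations of $\GL_n(F_w)$, by Boyer's argument \cite{Boy}. So the $\sigma_w$-part of the cohomology comes from the Lubin--Tate tower. There, inertia acts through the parameter of $\sigma_w$, up to duality and twist \cite{HT}. Every nonzero inertia-stable subspace of the multiplicity space thus has dimension at least $n\ge4$. This proves the claim.

Choose a Hecke operator $e$ which is the identity on $\sigma^K$ and zero on $A$. Suppose that $z\in\Theta(\pi')^K$ is algebraically trivial. Over a finite extension, $z=ez=\sum_i(e\Gamma_i)_*D_i$, where the $\Gamma_i$ are correspondences from curves $C_i$ and $D_i\in\mathrm{Pic}^0(C_i)\otimes\BC$. Each $e\Gamma_i$ is zero on $H^1(C_i)$. So its composite with the adjoint of $e\Gamma_j$ is a correspondence between curves which is zero on $H^1$, and hence on $\mathrm{Pic}^0\otimes\BC$. The projection formula for heights \cite{Bei} gives $\langle z,z\rangle=0$. By \eqref{definite}, $z=0$.
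\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be the constant of Theorem \ref{analytic}. It does not depend on $f$, so we may choose $f$ by Lemma \ref{iwahori} with $\varepsilon=c/4$. The root number in Theorem \ref{aipf} is $-1$. The local factors at $\Sigma$ are finite and positive at $\frac12$, since they are real and have no zero or pole for real $s\geq\frac12$. Hence $\varepsilon_f\le c/4$.

Let $\mathcal F_m$ be the set of $\pi$ with $\mu_m(\pi)>0$ such that Theorem \ref{aipf} applies to $\pi'$ and $L'(\frac12,\pi')>0$. By Theorem \ref{analytic} with $I=\mathbb R$, we have $\liminf\mu_m(\mathcal F_m)\ge c/2$. The numbers $\|\pi_S(f)\|_{\mathrm{HS}}$ are bounded, by uniform admissibility. Also $m(\pi)=1$, and $\vol K(m)$ has order $q^{-mn^2}$. Hence
\[
\sum_{\pi\in\mathcal F_m}\dim\pi_\fp^{K(m)}\gg q^{mn^2}.
\]

The components at $W$ are unramified twists of fixed representations. So there is a neat $K^\fp$, independent of $m$ and $\pi$, which fixes a nonzero vector in each $\sigma^\fp$. Put
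\[
\mathcal C_m=\sum_{\pi\in\mathcal F_m}\Theta(\pi')^{K^\fp K(m)}.
\]
By \eqref{definite}, the summand for $\pi$ has dimension at least $\dim\pi_\fp^{K(m)}$. By Howe duality, the summands are pairwise non-isomorphic simple Hecke modules. The sum is therefore direct, which gives (1). The map to the Griffiths group is Hecke-equivariant, so Lemma \ref{griffiths} gives (2). The summands are orthogonal for the height pairing, so \eqref{definite} gives (3).
\end{proof}

\end{document}
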